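\documentclass[a4paper, 11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cali}{\mathcal{I}}
\newcommand{\calu}{\mathcal{U}}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\sfx}{\mathsf{x}}
\newcommand{\sfy}{\mathsf{y}}
\newcommand{\ve}{\varepsilon}
\newcommand{\prob}{\mathrm{Prob}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\act}{\curvearrowright}

\begin{document}

\title[Inner amenable groups and the Schmidt property]{ICC inner amenable groups have the Schmidt property, but not all inner amenable groups do}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle Schmidt's question of whether every countable inner amenable group has a free ergodic measure-preserving action with a non-trivial central sequence in its full group.
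The answer is affirmative if the inner radical of the group is trivial or infinite, which covers the ICC case and the case of infinite AC-center.
It is negative in general: we construct a finitely generated counterexample with finite center.
We also show that a group has such an action if and only if it is orbitally inner amenable.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countable group.
It is called \textit{inner amenable} if its conjugation action on itself has an invariant mean which is \textit{diffuse}, i.e., vanishes on finite sets (\cite{ef}).
It has the \textit{Schmidt property} if it has a free ergodic probability-measure-preserving (p.m.p.) action whose full group contains a central sequence $(T_n)$ such that the measure of the support of $T_n$ tends to $1$.
The second property implies the first (\cite{js}), and Schmidt asked whether they are equivalent (\cite[Problem 4.6]{sc}, see also \cite[Problem 9.3]{ke}).

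Affirmative answers were obtained for residually finite groups with infinite FC-center by Popa and Vaes \cite{pv}, and for linear groups by Tucker-Drob \cite[Theorem 15]{td}.
Kida and Tucker-Drob \cite[Theorem 1.1]{ktd2} then proved the Schmidt property for all groups with infinite AC-center.
Here the \textit{FC-center} is the union of the finite conjugacy classes, and the \textit{AC-center} is the subgroup generated by the normal subgroups $L$ for which $G/C_G(L)$ is amenable.
Further examples are the \textit{stable} groups, i.e., those with a free ergodic p.m.p.\ action whose orbit equivalence relation absorbs the hyperfinite $\mathrm{II}_1$ relation under direct product.
However, even an ICC inner amenable group need not be stable (\cite{ki1}).

Call a mean on a normal subgroup $L$ of $G$ \textit{affinely invariant} if it is invariant under left translation by $L$ and conjugation by $G$.
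The \textit{inner radical} $\cali(G)$ is the subgroup generated by all normal subgroups carrying such a mean.
By \cite[Theorem 13]{td}, it carries one itself and contains the AC-center, the quotient $G/\cali(G)$ is ICC, and $G$ is inner amenable if $\cali(G)$ is infinite.
The following therefore contains the theorem of Kida and Tucker-Drob, which is not used in the proof.

\begin{thm}\label{thm-main}
Every countable inner amenable group whose inner radical is trivial or infinite has the Schmidt property.
\end{thm}

The remaining case is a true exception.
Following \cite{ktd1}, we call $G$ \textit{orbitally inner amenable} if it has a free ergodic p.m.p.\ action whose orbit equivalence relation is inner amenable (see Subsection \ref{subsec-finite}).
This lies between the Schmidt property and inner amenability.

\begin{thm}\label{thm-ex}
For each odd prime $p$, there exists a finitely generated inner amenable group $G$ with center $Z$ of order $p$ such that $G$ is not orbitally inner amenable, and hence does not have the Schmidt property, while $G/Z$ has the Schmidt property.
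\end{thm}

This answers Schmidt's question negatively.
It also gives negative answers to two questions from \cite{ktd1}: whether inner amenable groups are orbitally inner amenable, and whether the two properties pass to finite central extensions (\cite[Question 5.16]{ktd1}).
The next theorem identifies the groups which do have the Schmidt property.

\begin{thm}\label{thm-char}
For a countable group $G$, the following are equivalent:
\begin{enumerate}
\item $G$ has the Schmidt property.
\item $G$ is orbitally inner amenable.
\item Either $\cali(G)$ is infinite, or there is a p.m.p.\ action $G\act (X,\mu)$ such that $\cali(G)$ acts freely and the groupoid $G\ltimes (X,\mu)$ is inner amenable.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor-main}
Let $G$ be a countable inner amenable group.
\begin{enumerate}
\item[(i)] If $G$ is ICC, torsion-free or residually finite, then $G$ has the Schmidt property.
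\item[(ii)] There is a finite normal subgroup $F$ of $G$ such that $G/F$ has the Schmidt property.
\end{enumerate}
\end{cor}

\medskip

\noindent\textbf{A summary of the proofs.}
We study maps $t\colon X\to G$ which are almost equivariant for the conjugation action.
If $x\mapsto t(x)x$ can be far from surjective for such maps, then an infinite iterated skew product yields a stable action of $G$.
This in fact characterizes stability (Theorem \ref{thm-stable}).
For a non-stable group we thus gain a rigidity property.
It forces commutators of almost equivariant maps into the inner radical, by an argument modeled on Foguel's proof of the zero-two law \cite{fo}.
From commuting maps we obtain a central sequence for a possibly non-free action, and Theorem \ref{thm-free} converts it into one for a free action.

In the counterexample, the inner radical is the center of an infinite Heisenberg group $N$ with relative property (T).
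Rigidity would force the terms of a central sequence to commute with each other, whereas every diffuse conjugation-invariant mean is equidistributed for the commutator pairing of $N$.
The use of property (T) and of finite submodules to control conjugation-invariant means goes back to Vaes \cite{va} and Kida \cite{ki1}.
Chains of finite submodules moved along by one automorphism also appear in Li's finitely generated version of Vaes's group \cite{li}.

\medskip

\noindent\textbf{Organization of the paper.}
Section \ref{sec-stable} characterizes stable groups, and Section \ref{sec-free} constructs free actions.
Theorems \ref{thm-main} and \ref{thm-char} and Corollary \ref{cor-main} are proved in Section \ref{sec-rad}, and Theorem \ref{thm-ex} in Section \ref{sec-ex}.
Null sets are ignored throughout.

\section{Asymptotically equivariant maps and stability}\label{sec-stable}

\subsection{Notation}\label{subsec-not}

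Unless another action is specified, $G$ acts on itself and on its normal subgroups by conjugation, written $g\cdot h=ghg^{-1}$.
For a countable $G$-set $\Omega$, we equip the set $\prob(\Omega)$ of probability measures with the $\ell^1$-norm.
We often use Day's convexity argument: an invariant mean on $\Omega$ can be approximated, on finitely many given subsets, by a finitely supported $\xi\in\prob(\Omega)$ which is almost invariant in norm under finitely many given elements of $G$.
Conversely, weak${}^*$ cluster points of asymptotically invariant sequences in $\prob(\Omega)$ are invariant means.

Let $G\act (X_n,\mu_n)$ be p.m.p.\ actions.
A statement about $x\in X_n$ holds \textit{with high probability} (w.h.p.) if it holds on a set whose measure tends to $1$.
A sequence of Borel maps $f_n\colon X_n\to\Omega$ is \textit{asymptotically equivariant} if for each $g\in G$ we have $f_n(gx)=g\cdot f_n(x)$ w.h.p.
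For indicator functions, this is the notion of an \textit{asymptotically invariant} sequence of sets.

Let $G\act (X,\mu)$ be a p.m.p.\ action.
For a Borel map $t\colon X\to G$, we set $t^\circ x=t(x)x$.
Then $\mu(t^\circ B)\leq \mu(B)$ for all Borel sets $B$.
The \textit{full group} $[G\ltimes X]$ consists of the maps $t$ for which $t^\circ$ is bijective.
If $t^\circ$ is injective on $B$, then $t|_B$ extends to an element of the full group.
A sequence of Borel maps $t_n\colon X\to G$
\begin{itemize}
\item \textit{asymptotically fixes} a Borel set $B$ if $1_B(t_n^\circ x)=1_B(x)$ w.h.p.;
\item is \textit{central} if it is asymptotically equivariant and asymptotically fixes every Borel set;
\item is \textit{diffuse} if $\mu(\{t_n=g\})\to 0$ for each $g\in G$.
\end{itemize}
For sequences in the full group this is the usual notion of centrality (\cite[Remark 2.1]{ktd2}).
Centrality in the full group, diffuseness and asymptotic invariance are each expressed by countably many conditions of the form $\mu(B_n)\to 0$.
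Along a subsequence, they therefore pass to almost every ergodic component (cf.\ \cite[Lemma 2.2]{ktd2}).

By Jones and Schmidt \cite[Theorem 3.4]{js}, a free ergodic p.m.p.\ action is stable if and only if there are a central sequence $(T_n)$ in its full group and an asymptotically invariant sequence $(A_n)$ with $\mu(T_n^\circ A_n\bigtriangleup A_n)\not\to 0$.
By the above and Fatou's lemma, $G$ is stable as soon as such sequences exist for a free, not necessarily ergodic, action.

\subsection{Equivariant sampling}

For a countable $G$-set $\Omega$, let $W_\Omega=(0,\infty)^\Omega$, with the shift action and the product of standard exponential distributions.
For $\xi\in\prob(\Omega)$ and $w\in W_\Omega$, let $\sfs(\xi,w)$ be the almost surely unique $a\in\Omega$ minimizing $w_a/\xi(a)$.
It has law $\xi$, and $\sfs(g\cdot\xi,gw)=g\cdot\sfs(\xi,w)$.
The following is known (see \cite{as}).

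\begin{lem}\label{lem-sample}
The probability that $\sfs(\xi,w)\neq\sfs(\eta,w)$ is at most $\Vert\xi-\eta\Vert$.
\end{lem}

\begin{proof}
Put $d=\Vert\xi-\eta\Vert/2$.
If $\xi(a),\eta(a)>0$, then both samples equal $a$ with probability
\[\Bigl(\sum_{b}\max\Bigl\{\frac{\xi(b)}{\xi(a)},\frac{\eta(b)}{\eta(a)}\Bigr\}\Bigr)^{-1}\geq\frac{\min\{\xi(a),\eta(a)\}}{1+d}.\]
The sum over $a$ is at least $(1-d)/(1+d)\geq 1-2d$.
\end{proof}

In particular, if $(\xi_n)$ is asymptotically invariant, then the maps $\sfs(\xi_n,\cdot)$ are asymptotically equivariant.

\subsection{A characterization of stable groups}

Unlike the criteria in \cite{js} and \cite{ki2}, the following one does not require any sets to be asymptotically fixed.

\begin{thm}\label{thm-stable}
For a countable group $G$, the following are equivalent:
\begin{enumerate}
\item $G$ is not stable.
\item For all p.m.p.\ actions $G\act(X_n,\mu_n)$ and asymptotically equivariant maps $t_n\colon X_n\to G$, we have $\mu_n(t_n^\circ X_n)\to 1$.
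\item For all such $(t_n)$ and all asymptotically equivariant maps $f_n\colon X_n\to\Omega$ into a countable $G$-set, we have $f_n(t_n^\circ x)=t_n(x)\cdot f_n(x)$ w.h.p.
\end{enumerate}
\end{thm}

\begin{proof}
The Jones--Schmidt criterion shows that (3) implies (1), by taking $f_n=1_{A_n}$.

Assume (2).
Consider $X_n\times\{0,1\}^\Omega$, with the uniform product measure on the second factor.
The sets $A_n=\{(x,\sigma)\mid\sigma(f_n(x))=1\}$ are asymptotically invariant.
Hence the maps $b_n$ equal to $t_n$ on $A_n$ and to $e$ elsewhere are asymptotically equivariant.
Let $B_n$ be the set of points of $A_n$ which $b_n^\circ$ sends outside $A_n$.
Since $b_n^\circ$ is the identity outside $A_n$, its image equals the image of the complement of $B_n$.
By (2), the measure of $B_n$ tends to $0$.
This measure is one quarter of the measure of the set where the equation in (3) fails, so (3) follows.

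Finally suppose that (2) fails.
We then have asymptotically equivariant maps $b_n\colon X_n\to G$ and $\delta>0$ with $\mu_n(b_n^\circ X_n)\leq 1-\delta$.
We show that $G$ is stable.
Replace $X_n$ by its product with $W_G$, $\{0,1\}^G$ and a free action, letting $b_n$ depend on the first factor only.
The action is now free, and each point $y$ equivariantly determines a linear order on $G$ (by comparing coordinates in $W_G$) and a function $\sigma_y\colon G\to\{0,1\}$.

\medskip
\noindent\textbf{Step 1. Permuting the fibers of $b_n^\circ$.}
We drop the index $n$.
Set
\[D=\{\,(y,h)\in X\times G\mid b(h^{-1}y)=h\,\},\]
and equip $X\times G$ with the diagonal action and the product of $\mu$ and the counting measure.
The map $\iota(x)=(b^\circ x,b(x))$ is a measure-preserving bijection from $X$ onto $D$, with inverse $(y,h)\mapsto h^{-1}y$.
In particular the sections $D_y$ are finite.
For $h\in D_y$, let $h^+$ be the cyclic successor of $h$ in $D_y$ for the order determined by $y$.
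For $x$ with $\iota(x)=(y,h)$, we set $T(x)=(h^+)^{-1}h$, and we let $x\in A$ if and only if $\sigma_y(h)=1$.
Then $\iota(T^\circ x)=(y,h^+)$.
Thus $T\in[G\ltimes X]$, and
\begin{equation}\label{eq-bt}
b(T^\circ x)T(x)=b(x),\qquad
\mu(T^\circ A\bigtriangleup A)=\frac12\int_{\{|D_y|\geq2\}}|D_y|\,d\mu(y)\geq\frac{\delta}{2}.
\end{equation}

Fix $g\in G$ and put $D'=g^{-1}D$.
We have $\iota(x)\in D'$ if and only if $b(gx)=g\cdot b(x)$, so the measure of $D\bigtriangleup D'$ tends to $0$ as $n\to\infty$.
If $\iota(x)=(y,h)\in D'$, then $\iota(gx)=g\iota(x)$ and $1_A(gx)=1_A(x)$.
If moreover $h$ has the same successor in $D_y$ and in $D'_y$, then $T(gx)=g\cdot T(x)$.
The two successors can differ only if the successor of $h$ in $D_y\cup D'_y$ lies in $D_y\bigtriangleup D'_y$, which happens for at most $|D_y\bigtriangleup D'_y|$ elements $h$.
Hence $(T_n)$ is asymptotically equivariant and $(A_n)$ is asymptotically invariant.

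\medskip
\noindent\textbf{Step 2. An iterated skew product.}
Define a cocycle $c_n\colon G\times X_n\to G$ by $c_n(g,x)=b_n(gx)gb_n(x)^{-1}$.
For each $g$ we have $c_n(g,x)=g$ w.h.p., and $c_n(T_n(x),x)=e$ by \eqref{eq-bt}.
Passing to a subsequence, we find finite sets $F_n$ increasing to $G$ such that, outside a set of measure less than $2^{-n}$, we have $T_n(x)\in F_{n+1}$ and $c_n(g,x)=g$ for all $g\in F_n$.

Let $Z=\prod_nX_n$ with the product measure.
For $k\in\N$, define $\alpha_k(g)z=(g_nz_n)_n$, where
\[g_n=g\ \text{ for }n\geq k,\qquad g_{n-1}=c_n(g_n,z_n)\ \text{ for }2\leq n\leq k.\]
This is a finitely iterated skew product, hence a p.m.p.\ action.
If $c_{k+1}(g,z_{k+1})=g$, then $\alpha_{k+1}(g)z=\alpha_k(g)z$.
So $\alpha_k(g)z$ is almost surely eventually constant, and $\alpha_k(g)$ converges in the uniform topology.
The limit is a p.m.p.\ action $\alpha$.
Outside a set of measure less than $2^{-k}$, we have $\alpha(g)z=\alpha_k(g)z$ for all $g\in F_{k+1}$.
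The action $\alpha$ is free, since almost surely the $n$-th coordinate of $\alpha(g)z$ is $gz_n$ for all large $n$.

For the same reason, the maps $\tilde T_n(z)=T_n(z_n)$ are asymptotically equivariant and the sets $\tilde A_n=\{z\mid z_n\in A_n\}$ are asymptotically invariant for $\alpha$.
W.h.p.,
\[\alpha(\tilde T_n(z))z=\alpha_n(T_n(z_n))z=(z_1,\ldots,z_{n-1},\,T_n^\circ z_n,\,T_n(z_n)z_{n+1},\,T_n(z_n)z_{n+2},\ldots).\]
The right hand side defines an automorphism of $Z$ which fixes the first $n-1$ coordinates and moves $\tilde A_n$ by at least $\delta/2$.
Thus $\tilde T_n$ agrees w.h.p.\ with an element of the full group of $\alpha$, and these elements form a central sequence.
By the Jones--Schmidt criterion, $G$ is stable.
\end{proof}

\begin{cor}\label{cor-rigid}
Suppose that $G$ is not stable.
Let $G\act(X,\mu)$ be a p.m.p.\ action and $t_n\colon X\to G$ asymptotically equivariant maps.
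\begin{enumerate}
\item[(i)] We have $t_n(t_n^\circ x)=t_n(x)$ w.h.p., and $t_n$ agrees w.h.p.\ with an element of $[G\ltimes X]$.
Hence a statement holding w.h.p.\ at $x$ also holds w.h.p.\ at $t_n^\circ x$.
\item[(ii)] The sets asymptotically fixed by $(t_n)$ form a $G$-invariant sigma field.
\item[(iii)] The asymptotically equivariant sequences $X\to G$ which asymptotically fix a given family of sets form a group under pointwise multiplication.
\end{enumerate}
\end{cor}

\begin{proof}
The equation in (i) is Theorem \ref{thm-stable} (3) with $f_n=t_n$.
On the set where it holds, $t_n^\circ$ is injective, because $x=t_n(y)^{-1}y$ for $y=t_n^\circ x$.
Assertion (ii) follows from (i) and the fact that $t_n^\circ(gx)=gt_n^\circ x$ w.h.p.
If $(u_n)$ is also asymptotically equivariant, then Theorem \ref{thm-stable} (3) gives $(t_nu_n)^\circ x=u_n^\circ(t_n^\circ x)$ and $(t_n^{-1})^\circ(t_n^\circ x)=x$ w.h.p.
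Together with (i), this proves (iii).
\end{proof}

\section{Construction of a free action}\label{sec-free}

Results of the following kind are proved in \cite[Theorems 2.5 and 2.14]{ktd2} under assumptions on stabilizers and periods.

\begin{thm}\label{thm-free}
If some p.m.p.\ action $G\act(X,\mu)$ admits a diffuse central sequence, then $G$ has the Schmidt property.
\end{thm}

Since stable groups have the Schmidt property, we assume in this section that $G$ is not stable.
By Corollary \ref{cor-rigid} (i) and the ergodic decomposition, we may also assume that the action is ergodic.
We first control the pointwise powers $t_n^j$, using the idea of \cite[Lemmas 2.11 and 2.12]{ktd2}.

\begin{lem}\label{lem-power}
There is a diffuse central sequence $(t_n)$ such that $\mu(\{t_n^j=g\})\to0$ for all $j\in\Z$ and $g\in G\setminus\{e\}$.
\end{lem}

\begin{proof}
We may assume that $(t_n^q)$ is not diffuse for some diffuse central sequence $(t_n)$ and some $q\geq2$.
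Choose such a pair with $q$ minimal.
After passing to a subsequence, for some $c\in G$ the indicator functions of $\{t_n^q=c\}$ converge weakly to some $f\neq0$.
Then $\lim_k\lim_n\mu(\{t_k^q=c=t_n^q\})=\Vert f\Vert_2^2>0$.

Let $n_k$ grow sufficiently fast and set $r_k=t_k^{-1}t_{n_k}$.
The sequence $(r_k)$ is diffuse, and central by Corollary \ref{cor-rigid} (iii).
By centrality, $t_k(t_{n_k}^\circ x)=t_k(x)$ w.h.p., so $t_k(x)$ and $t_{n_k}(x)$ commute w.h.p.\ by Theorem \ref{thm-stable} (3).
The asymptotically invariant sets $B_k=\{r_k^q=e\}$ therefore satisfy $\liminf_k\mu(B_k)>0$.
By ergodicity, we may assume that $1_{B_k}$ converges weakly to a constant $\beta>0$.

For each $j$, there are thus arbitrarily large $k_1<\cdots<k_j$ such that $\bigcup_iB_{k_i}$ has measure greater than $1-(1-\beta)^j-1/j$.
Define $r(x)=r_{k_i}(x)$, where $i$ is least with $x\in B_{k_i}$, and $i=1$ if there is no such index.
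For fixed $j$ and $k_1\to\infty$, these maps form a diffuse central sequence.
A diagonal choice gives a diffuse central sequence whose $q$-th power is $e$ w.h.p.
Its powers with exponents $1,\ldots,q-1$ are diffuse by minimality of $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-free}]
Take $(t_n)$ as in Lemma \ref{lem-power}.
After a change on small sets, $t_n$ has finite range $E_n$.
We inductively choose finite sets $F_n$ increasing to $G$ and pass to a subsequence, choosing $F_n$ before $t_n$.
Let $P_n$ be the set of products $a_1^{j_1}\cdots a_{n-1}^{j_{n-1}}$ with $a_i\in E_i$ and $0\leq j_i\leq i$.
We require that $F_n$ contain $P_n^{-1}F_{n-1}P_n$ and $E_1,\ldots,E_{n-1}$, and that outside a set of measure less than $2^{-n}$,
\begin{enumerate}
\item[(a)] $t_n(gx)=g\cdot t_n(x)$ for all $g\in F_n$;
\item[(b)] $t_i(t_n^\circ x)=t_i(x)$ for all $i\leq n$;
\item[(c)] $t_n(x)^j\notin F_n\setminus\{e\}$ whenever $|j|\leq n$.
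\end{enumerate}
The case $i=n$ of (b) comes from Corollary \ref{cor-rigid} (i).
Call $x$ \textit{$n$-good} if (a)--(c) hold at $x$ for all indices at least $n$.
This fails on a set of measure less than $2^{1-n}$.
For $k\leq l$, define probability measures on $G$ by
\[\rho_n(x)=\frac1n\sum_{j=1}^n\delta_{t_n(x)^j},\qquad\rho_{k,l}(x)=\rho_k(x)*\cdots*\rho_l(x).\]
If $k\leq n\leq l$ and $x$ is $n$-good, then by (a) and (b),
\[\rho_{k,l}(t_n^\circ x)*\delta_{t_n(x)}=\rho_k(x)*\cdots*\rho_n(x)*\delta_{t_n(x)}*\rho_{n+1}(x)*\cdots*\rho_l(x),\]
which is within $2/n$ of $\rho_{k,l}(x)$.

Next let $g\in F_k\setminus\{e\}$ and let $x$ be $k$-good.
By (a), $\rho_{k,l}(gx)*\delta_g=\delta_g*\rho_{k,l}(x)$.
The support of this measure is disjoint from that of $\rho_{k,l}(x)$.
Otherwise $g\prod_{n=k}^lt_n(x)^{i_n}=\prod_{n=k}^lt_n(x)^{j_n}$ for some $1\leq i_n,j_n\leq n$.
For the largest $n$ with $t_n(x)^{i_n}\neq t_n(x)^{j_n}$, we would have $t_n(x)^{j_n-i_n}\in F_n\setminus\{e\}$, contradicting (c).

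Let $Y=X\times(0,\infty)^G\times(0,1]^G$, where the last two factors carry product exponential and Lebesgue measures and the right shift $(gw)(h)=w(hg)$.
Define $\ell_{k,l}\colon Y\to\{1,\ldots,k\}$ by
\[\ell_{k,l}(x,w,u)=\lceil k\,u(\sfs(\rho_{k,l}(x),w))\rceil,\]
and put $\ell_{k,l}=1$ for $k>l$.
For $k\leq l$, the value of $\ell_{k,l}$ at $g(x,w,u)$ is given by the same formula with $\rho_{k,l}(gx)*\delta_g$ in place of $\rho_{k,l}(x)$.
By Lemma \ref{lem-sample} and the two preceding paragraphs,
\begin{align}
\mathbb{P}\bigl(\ell_{k,l}(t_n^\circ y)\neq\ell_{k,l}(y)\bigr)&\leq 2/n+2^{1-n}&&(k\leq n\leq l),\label{eq-l1}\\
\mathbb{P}\bigl(\ell_{k,l}(gy)=\ell_{k,l}(y)\bigr)&\leq 1/k+2^{1-k}&&(k\leq l,\ g\in F_k\setminus\{e\}).\label{eq-l2}
\end{align}

Let $K$ be the compact space $\prod_n(E_n\times\{1,\ldots,n\})$.
Let $\zeta_l$ be the image of the measure on $Y$ under the map sending $y$ to the element $g\mapsto(t_n(gy),\ell_{n,l}(gy))_n$ of $K^G$.
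It is invariant under the right shift, and so is any weak${}^*$ cluster point $\zeta$ of $(\zeta_l)$.
For $z\in K^G$, write $z(e)=(\tilde t_n(z),\tilde\ell_n(z))_n$.
The events in (a), (b), \eqref{eq-l1} and \eqref{eq-l2} correspond to clopen subsets of $K^G$.
So the same estimates hold for $\tilde t_n$ and $\tilde\ell_k$ with respect to $\zeta$, and $\tilde t_n$ has the same law as $t_n$.

By \eqref{eq-l2}, the action $G\act(K^G,\zeta)$ is free.
The sequence $(\tilde t_n)$ is diffuse and asymptotically equivariant, and it asymptotically fixes the level sets of all $\tilde t_k$ and $\tilde\ell_k$.
By Corollary \ref{cor-rigid}, it is central and agrees w.h.p.\ with a sequence in the full group.
We conclude by passing to an ergodic component.
\end{proof}

\section{The inner radical and commuting means}\label{sec-rad}

\subsection{Conjugation-invariant means}

We convolve finitely additive measures on $G$ by $(m*m')(f)=\int\!\int f(gh)\,dm'(h)\,dm(g)$.
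This product is associative and preserves conjugation invariance.

\begin{lem}\label{lem-rad}
Let $m$ be a conjugation-invariant mean on $G$.
\begin{enumerate}
\item[(i)] If $m$ is invariant under left translation by a normal subgroup $L$, then $L$ has an affinely invariant mean.
In particular, every normal subgroup of $G$ contained in $\cali(G)$ has one.
\item[(ii)] If $m(\{\,h\mid h\cdot a=b\,\})>0$, then $a^{-1}b\in\cali(G)$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\xi\in\prob(G)$, define $\Phi(\xi)\in\prob(L)$ by $\Phi(\xi)(l)=\sum_h\xi(lh)\xi(h)/\xi(Lh)$, summing over the support of $\xi$.
The map $\Phi$ commutes with conjugation, and $\Vert\delta_l*\Phi(\xi)-\Phi(\xi)\Vert\leq\Vert\delta_l*\xi-\xi\Vert$ for $l\in L$.
It is $3$-Lipschitz, since so is $\xi\mapsto\xi\otimes\xi/\Vert\xi\Vert$ on the positive measures on each coset.
Assertion (i) now follows from Day's argument.

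For (ii), put $c=a^{-1}b$ and let $\nu$ be the restriction of $m$ to $\{h\mid h\cdot a=b\}$, of mass $\beta>0$.
On this set $ch=a^{-1}ha$.
Hence $\nu\leq m$ and $\delta_c*\nu\leq m$.
The positive finitely additive measures of mass $\beta$ satisfying these two inequalities form a weak${}^*$ compact convex set, invariant under conjugation by $c$.
We may thus replace $\nu$ by one which commutes with $\delta_c$.
With $u=(\delta_e+\delta_c)/2$, we have $m=u*\nu+\rho$, where $\rho\geq0$ has mass $1-\beta$ and commutes with $\delta_c$.
Expanding the $k$-th power, we obtain
\[\Vert\delta_c*m^{*k}-m^{*k}\Vert\leq\sum_{j=0}^k\binom kj\beta^j(1-\beta)^{k-j}\Vert(\delta_c-\delta_e)*u^{*j}\Vert\to0,\]
because $\Vert(\delta_c-\delta_e)*u^{*j}\Vert\to0$ as $j\to\infty$.
A cluster point of $(m^{*k})$ is therefore a conjugation-invariant mean which is invariant under left translation by $c$, and hence by the normal closure of $c$.
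By (i), $c\in\cali(G)$.
\end{proof}

\subsection{The case of finite inner radical}\label{subsec-finite}

If the groupoid $G\ltimes(X,\mu)$ of a p.m.p.\ action is inner amenable in the sense of \cite[Definition 3.1]{ktd1}, then there are Borel maps $X\ni x\mapsto\xi_n^x\in\prob(G)$ such that, for all $g\in G$ and all Borel sets $B\subset X$,
\begin{enumerate}
\item[(I1)] $\int\Vert\xi_n^{gx}-g\cdot\xi_n^x\Vert\,d\mu(x)\to0$;
\item[(I2)] $\int\xi_n^x(g)\,d\mu(x)\to0$;
\item[(I3)] $\int\xi_n^x(\{\,h\mid1_B(hx)\neq1_B(x)\,\})\,d\mu(x)\to0$.
\end{enumerate}
We use only these consequences of the definition.
For a free action, the groupoid is the orbit equivalence relation.
A non-trivial central sequence $(T_n)$ in its full group witnesses inner amenability through $\xi_n^x=\delta_{T_n(x)}$ (see \cite{ktd1}).

\begin{prop}\label{prop-finite}
Suppose that $F=\cali(G)$ is finite.
Let $G\act(X,\mu)$ be a p.m.p.\ action such that $F$ acts freely and there are maps $(\xi_n)$ satisfying \textup{(I1)--(I3)}.
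Then $G$ has the Schmidt property.
\end{prop}

\begin{proof}
We may assume that $G$ is not stable.
Let $(Y,\nu)$ be the product $X\times(W_G)^\N$.
For $y=(x,(w_n)_n)\in Y$, set $t_n(y)=\sfs(\xi_n^x,w_n)$.
By Corollary \ref{cor-rigid} (iii), the asymptotically equivariant sequences $Y\to G$ which asymptotically fix all sets pulled back from $X$ form a group $\calu$.
By (I1), (I3) and Lemma \ref{lem-sample}, $(t_n)\in\calu$.
We claim that
\begin{equation}\label{eq-comm}
\ve_k:=\sup_{(u_n)\in\calu}\limsup_n\nu(\{[t_k,u_n]\neq e\})\to0\quad\text{as }k\to\infty.
\end{equation}

Suppose that $\ve_k>\ve>0$ for infinitely many $k$, and consider only those $k$.
Choose a Borel map $\ell\colon X\to F$ with $\ell(cx)=c\ell(x)$ for $c\in F$.
Choose finite sets $E_k\ni e$ with $t_k(y)\in E_k$ w.h.p.
Let $v_k$ be a sufficiently late, suitable term of a sequence in $\calu$ witnessing $\ve_k>\ve$.
Then $\nu(\{[t_k,v_k]\neq e\})>\ve$, the sequence $(v_k)$ is asymptotically equivariant, and w.h.p.\ the element $h=v_k(y)$ satisfies the following for all $a\in E_k$:
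\begin{itemize}
\item $\ell(ahx)=\ell(ax)$;
\item if $h\cdot a\in E_k$, then $(h\cdot a)a^{-1}\in F$.
\end{itemize}
The second condition can be arranged by Lemma \ref{lem-rad} (ii), since the laws of the terms of a sequence in $\calu$ are asymptotically conjugation-invariant.

Put $a=t_k(y)$ and $b=h\cdot a$.
By Theorem \ref{thm-stable} (3), $b=t_k(hy)$ w.h.p.
The statements $t_k(y)\in E_k$ and $\ell(t_k(y)x)=\ell(x)$ hold w.h.p.\ at $y$, and hence also at $hy$.
Thus w.h.p.\ we have $b\in E_k$, $ba^{-1}\in F$ and
\[\ell(bhx)=\ell(hx)=\ell(x)=\ell(ax)=\ell(ahx).\]
This forces $b=a$, a contradiction.
So \eqref{eq-comm} holds.

Pass to a subsequence such that, for each $a\in G$, the functions $x\mapsto\xi_n^x(C_G(a))$ converge weak${}^*$ to some $\kappa_a\in L^\infty(X)$.
Set $N_x=\{a\mid\kappa_a(x)=1\}$.
Then $e\in N_x$, and $N_{gx}=g\cdot N_x$ by (I1).
If one of $h_1,\ldots,h_j$ lies outside a subgroup, then so do at least half of the $2^j$ products $h_1^{e_1}\cdots h_j^{e_j}$ with $e_i\in\{0,1\}$.
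We apply this to $C_G(t_k(y))$ and $t_{n_1}(y),\ldots,t_{n_j}(y)$, and use that $\calu$ is a group.
As $n_1,\ldots,n_j\to\infty$, the probability that $t_k$ commutes with all of $t_{n_1},\ldots,t_{n_j}$ is at least $1-2\ve_k-o(1)$.
The maps $t_n$ are independent given $x$, so taking the limits one at a time yields
\[\int\sum_a\xi_k^x(a)\kappa_a(x)^j\,d\mu(x)\geq1-2\ve_k.\]
Letting $j\to\infty$, we get $\int\xi_k^x(N_x)\,d\mu(x)\geq1-2\ve_k$.
After moving the mass of $G\setminus N_x$ to $e$, we may assume that $\xi_k^x$ is supported on $N_x$.
This affects neither (I1)--(I3) nor the functions $\kappa_a$.

Let $Y'$ be the factor of $X\times W_G$ given by $(x,w)\mapsto(x,w')$, where $w'_a=1_{N_x}(a)w_a$.
The maps $t'_n=\sfs(\xi_n^x,w)$ are defined on $Y'$.
They form a diffuse, asymptotically equivariant sequence which asymptotically fixes the sets pulled back from $X$.
Fix $a\in G$ and write $h=t'_n(x,w')$.
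W.h.p., either $a\in N_x$ and $h$ commutes with $a$, or $a$ belongs to neither $N_x$ nor $N_{hx}$.
In both cases $(hw')_a=w'_a$.
Thus $(t'_n)$ is central by Corollary \ref{cor-rigid} (ii), and Theorem \ref{thm-free} applies.
\end{proof}

\subsection{The other case}

Let $N$ be a normal subgroup of $G$.
Call a mean $m$ on $N$ \textit{commuting} if it is diffuse, invariant under $G$-conjugation, and satisfies $m(C_N(a))=1$ for all $a\in N$.

\begin{lem}\label{lem-commuting}
If some normal subgroup $N$ of $G$ has a commuting mean, then $G$ has the Schmidt property.
\end{lem}

\begin{proof}
We may assume that $G$ is not stable.
Choose asymptotically invariant $\xi_n\in\prob(N)$ with $\xi_n(a)\to0$ and $\xi_n(C_N(a))\to1$ for all $a\in N$.
The maps $\sfs(\xi_n,\cdot)$ on $W_N$ form a diffuse, asymptotically equivariant sequence which asymptotically fixes every set depending on one coordinate.
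Apply Corollary \ref{cor-rigid} (ii) and Theorem \ref{thm-free}.
\end{proof}

\begin{prop}\label{prop-infinite}
If $I=\cali(G)$ is infinite, then $G$ has the Schmidt property.
\end{prop}

\begin{proof}
Assuming that $G$ is not stable, we find a commuting mean.
For a normal subgroup $L$ of $G$ contained in $I$, let $m_L$ be an affinely invariant mean on $L$ (Lemma \ref{lem-rad} (i)).
It is diffuse if $L$ is infinite.

We first show that $I$ equals its own FC-center $I_0$.
Otherwise $m_I(I\setminus I_0)\geq1/2$, and there are finitely supported, asymptotically conjugation-invariant $\xi_n\in\prob(I)$ with $\xi_n(I\setminus I_0)\geq1/3$.
Let $S_n$ be the support of $\xi_n$.
For $a\in S_n\setminus I_0$, the set $\{h\in I\mid h\cdot a\in S_n\}$ is a finite union of left cosets of a subgroup of infinite index, and so is $m_I$-null.
Choose asymptotically conjugation-invariant $\eta_n\in\prob(I)$ giving each of these sets measure less than $1/n$.
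The maps $f_n(w,w')=\sfs(\xi_n,w)$ and $t_n(w,w')=\sfs(\eta_n,w')$ on $W_I\times W_I$ then violate Theorem \ref{thm-stable} (3), since $f_n$ takes all its values in $S_n$.

Let $F$ be the FC-center of $G$.
Suppose that $F$ is infinite, and write it as an increasing union of finite conjugation-invariant sets $K_n$.
The infinite normal subgroup $C_F(K_n)$ contains a finite conjugacy class of $G$ disjoint from $K_n$.
A cluster point of the uniform measures on these classes is a commuting mean on $F$.

Suppose now that $F$ is finite.
Put $J=C_I(F)$ and $Z=J\cap F$.
Then $J$ is infinite and normal in $G$, the group $Z$ is finite and central in $J$, and $J/Z$ has no non-trivial finite $G$-invariant subgroup.

\medskip
\noindent\textbf{Case 1. The group $J/Z$ has a non-trivial abelian $G$-invariant subgroup.}
Its preimage $A$ in $J$ is infinite.
For $\chi\in\widehat Z$ and $a\in A$, the function $h\mapsto\chi([h,a])$ is a character of $A$ with finite range.
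Let $B$ be the group generated by these characters.
The map $(a_\chi)_\chi\mapsto\prod_\chi\chi([\,\cdot\,,a_\chi])$ is a homomorphism from $A^{\widehat Z}$ onto $B$.
It is $G$-equivariant if $G$ acts both on $A$ and on the finite index set $\widehat Z$.
Approximate $m_A$ by Day's argument, take product measures on $A^{\widehat Z}$, and push them to $B$.
We obtain finitely supported $\zeta_n\in\prob(B)$ which are asymptotically invariant under $G$ and under translations of $B$.

Distinct characters are orthonormal with respect to $m_A$.
Hence the bounded functions $\psi_n=\sum_{\beta\in B}\zeta_n(\beta)^{1/2}\beta$ on $A$ are unit vectors in $L^2(m_A)$, asymptotically invariant under $G$ and under multiplication by each $\beta\in B$.
A cluster point $m$ of the diffuse means $|\psi_n|^2m_A$ is therefore diffuse and conjugation-invariant, and satisfies $\int|\beta-1|^2\,dm=0$.
So $m(\ker\beta)=1$ for all $\beta\in B$.
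Each $C_A(a)$ is a finite intersection of such kernels, and thus $m$ is commuting.

\medskip
\noindent\textbf{Case 2. There is no such subgroup.}
Then $J/Z$ has trivial center, and all its conjugacy classes are finite.
In such a group each element has finite normal closure, by results of Baer and Dicman (\cite[Section 14.5]{ro}).
Let $\Sigma$ be the set of minimal normal subgroups of $J/Z$, all of which are finite.
Distinct members of $\Sigma$ commute.
The abelian members generate an abelian $G$-invariant subgroup, so there are none, and all members are perfect.

For $M\in\Sigma$, let $M^*$ be the commutator subgroup of the preimage of $M$ in $J$.
It is finite and maps onto $M$.
If $M'\neq M$ and $h\in(M')^*$, then $a\mapsto[a,h]$ is a homomorphism from the preimage of $M$ into $Z$.
Hence $M^*$ and $(M')^*$ commute.
Let $N$ be the subgroup generated by all $M^*$, which is normal in $G$.

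To each $h\in J\setminus Z$, assign the uniform measure on the finite non-empty set of members of $\Sigma$ contained in the normal closure of $hZ$ in $J/Z$.
Integrating against $m_J$, we obtain a $G$-invariant mean on $\Sigma$.
It is diffuse, because a finite orbit in $\Sigma$ would generate a finite $G$-invariant subgroup.
Integrating the uniform measures on the disjoint sets $M^*\setminus Z$ against this mean, we obtain a diffuse conjugation-invariant mean on $N$.
It is commuting, since each element of $N$ commutes with all but finitely many $M^*$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorems \ref{thm-main} and \ref{thm-char}]
If $\cali(G)$ is infinite, apply Proposition \ref{prop-infinite}.
If $G$ is inner amenable and $\cali(G)$ is trivial, apply Proposition \ref{prop-finite} to the action on a point.
This proves Theorem \ref{thm-main}.
In Theorem \ref{thm-char}, the implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are immediate, and (3)$\Rightarrow$(1) follows from the two propositions.
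\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
We may assume that $F=\cali(G)$ is finite.
If $G$ is ICC or torsion-free, then $F$ is trivial.
In general $G/F$ is ICC and inner amenable, which gives (ii).
If $G$ is residually finite, choose a finite index normal subgroup $G_0$ with $G_0\cap F=\{e\}$.
Let $m$ be a diffuse conjugation-invariant mean and $\check m$ its image under inversion.
Then $\check m*m$ is diffuse and gives $G_0$ positive mass.
Approximating its normalized restriction to $G_0$, we obtain constant maps $\xi_n$ satisfying (I1)--(I3) for $X=G/G_0$.
Proposition \ref{prop-finite} applies.
\end{proof}

\section{An inner amenable group without the Schmidt property}\label{sec-ex}

Fix an odd prime $p$ and put $\F=\Z/p\Z$.
Let $V$ be an $\F$-vector space of countably infinite dimension with a non-degenerate alternating form $\omega$.
Such a space is unique up to isometry.
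By Witt's theorem, each isometry between finite-dimensional subspaces extends to an element of $\Sp(V)$ which preserves a finite-dimensional non-degenerate subspace containing them.

Let $U\subset V$ be finite-dimensional.
We say that subspaces $W_0,\ldots,W_n$ of the same finite dimension are \textit{in general position over $U$} if the sum $U+W_0+\cdots+W_n$ is direct, $W_0+\cdots+W_n$ is totally isotropic, and $U\cap W_i^\perp=0$ for each $i$.

\begin{lem}\label{lem-witt}
Let $(W_i)_{i=0}^n$ and $(W'_i)_{i=0}^n$ be in general position over $U$, with the same dimension.
Then each isometry $\theta$ of $U$ extends to an element of $\Sp(V)$ sending $W_i$ onto $W'_i$ for all $i$.
\end{lem}

\begin{proof}
The maps $w\mapsto\omega(w,\cdot)$ on $W_i$ and $w\mapsto\omega(w,\theta\,\cdot)$ on $W'_i$ are surjections onto the dual of $U$.
Some linear isomorphism $W_i\to W'_i$ therefore intertwines them.
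The direct sum of $\theta$ and these isomorphisms is an isometry, and Witt's theorem applies.
\end{proof}

\subsection{A module with many finite submodules}

Let $R=\F\langle\sfx,\sfy\rangle$ be the free unital algebra on two generators.
We use that the elementary group $\mathrm{EL}_3(R)$ has property (T) (\cite[Theorem 1.1]{ejz}), and that the pair $(\mathrm{EL}_2(R)\ltimes R^2,R^2)$ has property (T) (\cite{ka}).
Both results hold for all finitely generated associative unital rings.
Since $R^3$ is the sum of two coordinate copies of $R^2$, the pair $(\mathrm{EL}_3(R)\ltimes R^3,R^3)$ also has property (T).

\begin{prop}\label{prop-module}
There are an isometric action of $\Lambda=\mathrm{EL}_3(R)$ on $V$ and an invariant subspace $A$ such that
\begin{enumerate}
\item[(i)] $\Lambda\ltimes A$ has property \textup{(T)}, and $A^\perp=0$;
\item[(ii)] for each finite-dimensional $U$ and each $n$, there are $\Lambda$-invariant subspaces $W_0,\ldots,W_n$ of arbitrarily large dimension in general position over $U$.
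\end{enumerate}
\end{prop}

\begin{proof}
Let $r\mapsto r^*$ be the anti-automorphism of $R$ reversing words, and let $R_k$ be the span of the words of length at most $k$.
The dual $Q^\vee$ of a finite left $R$-module $Q$ is a left module via $(r\phi)(q)=\phi(r^*q)$.
For $k\geq1$ and $0\leq i\leq k$, we inductively construct finite modules $Q_{k,i}$ and module maps $\pi_{k,i}\colon R\oplus B_k\to Q_{k,i}$, where $B_k=\bigoplus_{l<k}\bigoplus_iQ_{l,i}^\vee$, such that
\begin{enumerate}
\item[(a)] $\dim Q_{k,i}$ does not depend on $i$, and $\pi_{k,i}$ is injective on $R_k\oplus B_k$;
\item[(b)] the map $R\to\bigoplus_{l\leq k}\bigoplus_iQ_{l,i}=B_{k+1}^\vee$ given by the $\pi_{l,i}$ is surjective.
\end{enumerate}

Given $B_k$, take a large integer $d>\dim B_k$ and distinct monic irreducible polynomials $f_0,\ldots,f_k$ of degree $d$.
Put $S_i=\F[\sfx]/(f_i)$ and choose linear surjections $\beta_i\colon S_i\to B_k$.
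Let $Q_{k,i}=S_i\oplus B_k$ as an $\F[\sfx]$-module.
Let $\sfy$ act on $B_k$ as given, and on the basis $\{\sfx^j\}_{0\leq j<d}$ of $S_i$ by
\[\sfx^j\mapsto\bigl(\sfx^{(k+1)(j+1)},\,\beta_i(\sfx^j)\bigr).\]
Set $\pi_{k,i}(r,b)=r(1,0)+(0,b)$.
If $d$ is large, then in $Q_{k,i}/B_k$ each word of length at most $k$ sends $1$ to a basis vector $\sfx^j$.
The word can be recovered from $j$ by repeated division by $k+1$.
This proves (a).
The $f_i$ are coprime to each other and to the minimal polynomial of $\sfx$ on $B_k$ and on $B_k^\vee$.
By the Chinese remainder theorem and the induction hypothesis, the image of $R$ in $B_k^\vee\oplus\bigoplus_iQ_{k,i}$ contains $B_k^\vee$ and each $S_i$.
Applying $\sfy$ to $S_i$, we see that it contains $Q_{k,i}$.
This proves (b).

Put $B=\bigcup_kB_k$ and $M=R\oplus B$.
Given a linear functional $\tau$ on $R$ with $\tau(r^*)=\tau(r)$, define a symmetric bilinear form on $M$ as follows.
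On $R$, let $\langle r,r'\rangle=\tau(r^*r')$.
For each $k$, let $\bigoplus_iQ_{k,i}^\vee$ be totally isotropic, and let $\langle\phi,v\rangle=\phi(\pi_{k,i}v)$ for $\phi\in Q_{k,i}^\vee$ and $v\in R\oplus B_k$.
Then $\langle rv,v'\rangle=\langle v,r^*v'\rangle$ for all $r\in R$ and $v,v'\in M$.

We can choose $\tau$ so that no non-zero $r+b\in M$ is orthogonal to $R$.
For $r=0$ this holds by (b).
For $r\neq0$, orthogonality prescribes the values of $\tau$ on the elements $r^*\sfx^jr$ with $j\geq0$, which are $*$-invariant and linearly independent.
Since $p$ is odd, the admissible functionals $\tau$ form the dual group of the space of $*$-invariant elements.
Each of the countably many pairs $(r,b)$ thus excludes only a Haar null set of $\tau$.

We identify $V$ with $M^3\oplus M^3$, equipped with the form
\[\omega((v,v'),(w,w'))=\sum_{j=1}^3\bigl(\langle v_j,w'_j\rangle-\langle v'_j,w_j\rangle\bigr),\]
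and set $A=R^3\oplus R^3$.
Then $A^\perp=0$.
Let $g\in\Lambda$ act by $(v,v')\mapsto(gv,(g^*)^{-1}v')$, where $(g^*)_{ij}=(g_{ji})^*$.
This action is isometric.
As $g\mapsto(g^*)^{-1}$ is an automorphism of $\Lambda$, both summands of $A$ have relative property (T) in $\Lambda\ltimes A$, and (i) follows.
For large $k$ we have $U\subset(R_k\oplus B_k)^6$.
The subspaces $W_i=(Q_{k,i}^\vee)^6$ with $0\leq i\leq n$ then satisfy (ii), by (a).
\end{proof}

\subsection{Two generic isometries}

\begin{prop}\label{prop-generic}
There are $s,u\in\Sp(V)$ such that
\begin{enumerate}
\item[(i)] $V=A+sA$;
\item[(ii)] the group $\langle s,u\rangle$ is transitive on $V\setminus\{0\}$;
\item[(iii)] for each $n$, there is a finite non-zero subspace $W$ such that $W,uW,\ldots,u^nW$ are all invariant under $\Lambda$ and $s$.
\end{enumerate}
\end{prop}

\begin{proof}
Identify $V$ isometrically with an orthogonal sum $\bigoplus_\Z V_0$ of copies of an infinite-dimensional non-degenerate space, and let $u_0$ be the shift.
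We first show that for each finite-dimensional $U$, each $n$ and each large $d$, there is a $d$-dimensional $W'$ such that $W',u_0W',\ldots,u_0^nW'$ are in general position over $U$.

Choose a finite-dimensional non-degenerate $P_0\subset V_0$ and $l\in\N$ such that $P=\bigoplus_{|j|\leq l}P_0$ contains $u_0^{-i}U$ for $0\leq i\leq n$.
Choose a linear injection $q\mapsto\bar q$ from $P_0$ into its orthogonal complement in $V_0$ which reverses the sign of $\omega$, and extend it coordinatewise to $\bigoplus_\Z P_0$.
For $d\geq\dim P$, choose a $d$-dimensional totally isotropic $L\subset V_0$ orthogonal to $P_0+\bar P_0$, placed in the $0$-th summand.
Choose a linear surjection $\pi\colon L\to P$ and set $W'=\{\,v+\pi v+\overline{\pi v}\mid v\in L\,\}$.
The $L$-components make the sum $U+\sum_iu_0^iW'$ direct.
The other two components cancel in $\omega$, so $\sum_iu_0^iW'$ is totally isotropic.
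Finally, $u_0^iW'$ pairs with $U$ as does the non-degenerate space $u_0^iP\supset U$.

With the topology of pointwise convergence, $\Sp(V)$ is Polish.
For $(\theta,s)\in\Sp(V)^2$, put $u=\theta u_0\theta^{-1}$.
By the Baire category theorem, it suffices to show that the following open conditions are dense: that a given $v$ lies in $A+sA$; that given non-zero vectors $v,w$ lie in the same orbit; and that (iii) holds for a given $n$.
So let $\theta$ and $s$ preserve a finite-dimensional non-degenerate subspace $U$.
We may change them as long as their restrictions to $U$ are kept.
Note that $\Sp(U^\perp)$ is transitive on $U^\perp\setminus\{0\}$.

Since $A^\perp=0$, there is $a\in A$ with $v-a\in U^\perp$.
If $v\neq a$, choose a non-zero $a'\in A\cap U^\perp$ and change $s$ on $U^\perp$ so that $sa'=v-a$.
This gives the first condition.
For large $k$, the vectors $u^kv$ and $u^kw$ lie in $U^\perp$.
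Changing $s$ on $U^\perp$ so that $su^kv=u^kw$ gives the second.
For the third, take $\Lambda$-invariant $W_0,\ldots,W_n$ of large dimension $d$ as in Proposition \ref{prop-module} (ii), and $W'$ of dimension $d$ as above.
By Lemma \ref{lem-witt}, we can change $\theta$ and $s$ so that $\theta u_0^iW'=W_i$ and $sW_i=W_i$ for all $i$.
Then $u^iW_0=W_i$.
\end{proof}

\subsection{The group}

Let $\Gamma$ be the free product of $\Lambda$ with a free group of rank two, whose generators act on $V$ as $s$ and $u$ and are denoted by the same letters.
Let $N=V\times\F$ be the Heisenberg group, with product
\[(v,\alpha)(w,\beta)=(v+w,\,\alpha+\beta+\omega(v,w)).\]
We write $Z=\{0\}\times\F$ for its center and $\bar h\in V$ for the image of $h\in N$.
Then $[a,h]=(0,2\omega(\bar a,\bar h))$.
Let $\Gamma$ act on the first coordinate of $N$, and define
\[G=\Gamma\ltimes N.\]

The subgroup $\Lambda\ltimes(A\times\F)$ is a finite extension of $\Lambda\ltimes A$, so it has property (T) and is finitely generated.
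By Proposition \ref{prop-generic} (i), $N$ is the product of $A\times\F$ and its conjugate by $s$.
Hence $G$ is finitely generated.
Moreover, every asymptotically invariant sequence of unit vectors in a unitary representation of $G$ is asymptotically invariant uniformly under $N$.
Its distance to the subspace of $N$-invariant vectors thus tends to $0$.
In particular the pair $(G,N)$ has property (T).

For $W$ as in Proposition \ref{prop-generic} (iii), average the uniform measures on the sets $(u^iW\setminus\{0\})\times\F$ over $0\leq i\leq n$.
The result is invariant under conjugation by $N$, $\Lambda$ and $s$, and is moved by at most $2/(n+1)$ under $u$.
A cluster point is a conjugation-invariant mean on $N\setminus Z$, which is diffuse since $\Gamma$ is transitive on $V\setminus\{0\}$.
So $G$ and $G/Z=\Gamma\ltimes V$ are inner amenable.
The latter is ICC, because $\Gamma$ is ICC and transitive on $V\setminus\{0\}$.
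Therefore $Z$ is the center of $G$, and $G/Z$ has the Schmidt property by Corollary \ref{cor-main}.

Fix a non-trivial character $\chi$ of $\F$.

\begin{lem}\label{lem-equi}
If $m$ is a $\Gamma$-invariant mean on $V\setminus\{0\}$, then $\int\chi(\omega(v,w))\,dm(w)=0$ for all $v\neq0$.
\end{lem}

\begin{proof}
By transitivity, the integral is a constant $c$ independent of $v\neq0$.
Averaging over a finite subspace $U$, we get $m(U^\perp)=c+(1-c)/|U|$.
The formula $m'(B)=\inf_Um(B\cap U^\perp)$ thus defines a $\Gamma$-invariant, finitely additive measure of total mass $c$, concentrated on $v^\perp$ for every $v$.
If $c\neq0$, then Day's argument gives asymptotically invariant $\eta_n\in\prob(V\setminus\{0\})$ with $\eta_n(v^\perp)\to1$ for all $v$.
Let $G$ act on $\ell^2(V\setminus\{0\})$, with $\Gamma$ permuting the basis and $h\in N$ multiplying by the function $\chi(\omega(\bar h,\cdot))$.
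The vectors $\eta_n^{1/2}$ are asymptotically invariant.
But there is no non-zero $N$-invariant vector, since $\omega$ is non-degenerate.
This contradicts property (T) of the pair $(G,N)$.
\end{proof}

\subsection{Absence of inner amenable actions}

The following completes the proof of Theorem \ref{thm-ex}.

\begin{prop}
Let $G\act(X,\mu)$ be a p.m.p.\ action such that $Z$ acts freely.
Then there are no maps $(\xi_n)$ satisfying \textup{(I1)--(I3)}.
\end{prop}

\begin{proof}
Suppose that such maps exist.
The only conjugation-invariant mean on the free product $\Gamma$ is the point mass at $e$ (\cite[Th\'eor\`eme 5 (c)]{bh}).
With (I1) and (I2), this gives $\int\xi_n^x(N\setminus Z)\,d\mu(x)\to1$.
Let $\bar\xi_n^x$ be the image in $V$ of the restriction of $\xi_n^x$ to $N$.

We claim that for each $v\neq0$, the functions $f_n(x)=\sum_w\bar\xi_n^x(w)\chi(\omega(v,w))$ converge weakly to $0$.
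Let $f$ be the weak limit of a subsequence, to which we pass.
Define measures on $V$ by
\[\eta_{n,k}(w)=\int\sum_{w'}\bar\xi_n^x(w+w')\,\bar\xi_k^x(w')\,d\mu(x),\]
so that $\langle f_n,f_k\rangle=\sum_w\eta_{n,k}(w)\chi(\omega(v,w))$.
As $n,k\to\infty$, these measures are asymptotically $\Gamma$-invariant by (I1), and their mass tends to $1$.
For fixed $k$, we have $\eta_{n,k}(0)\to0$ by (I2).
Choose $n_k\to\infty$ such that $\eta_{n_k,k}(0)\to0$ and $\langle f_{n_k},f_k\rangle\to\Vert f\Vert_2^2$.
Applying Lemma \ref{lem-equi} to a cluster point of $(\eta_{n_k,k})$, we get $f=0$, as claimed.
By Fourier inversion on $\F$, for all $a\in N\setminus Z$ and $z\in Z$,
\begin{equation}\label{eq-unif}
\xi_n^x(\{\,h\in N\mid h^{-1}ah=az\,\})\to1/p\quad\text{weak${}^*$ in }L^\infty(X).
\end{equation}

The functions $(x,a)\mapsto\xi_k^x(a)^{1/2}$ are asymptotically invariant unit vectors in $L^2(X\times G)$ for the diagonal action.
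Project them onto the $N$-invariant vectors and take squares.
The projections lie in the closed convex hulls of the $N$-orbits, so we obtain functions $\zeta_k^x(a)\in[0,1]$ such that
\[\int\Vert\zeta_k^x-\xi_k^x\Vert\,d\mu(x)\to0,\qquad\zeta_k^{hx}(a)=\zeta_k^x(h^{-1}ah)\ \text{ for }h\in N.\]
Fix $k$ and $a\in N\setminus Z$.
Applying (I3) to the bounded function $x\mapsto\zeta_k^x(a)$, we see that
\[\int\sum_{h\in N}\xi_n^x(h)\,|\zeta_k^x(h^{-1}ah)-\zeta_k^x(a)|\,d\mu(x)\to0\quad\text{as }n\to\infty.\]
By \eqref{eq-unif}, the limit equals $p^{-1}\sum_{z\in Z}\int|\zeta_k^x(az)-\zeta_k^x(a)|\,d\mu(x)$.
Hence $\zeta_k^x$ is constant on each coset of $Z$ in $N\setminus Z$.

Let $B$ be a Borel fundamental domain for $Z$, so that $\mu(B)=1/p$.
For each $x$, each coset of $Z$ contains exactly one element $a$ with $ax\in B$.
Therefore
\[\int_B\sum_{a\in N\setminus Z}\zeta_k^x(a)1_B(ax)\,d\mu(x)=\frac1p\int_B\zeta_k^x(N\setminus Z)\,d\mu(x)\to\frac1{p^2}\]
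as $k\to\infty$.
By (I3), however, the left hand side tends to $\mu(B)=1/p$.
This is a contradiction.
\end{proof}

\begin{thebibliography}{KTD2}

\bibitem[AS]{as} O. Angel and Y. Spinka, Pairwise optimal coupling of multiple random variables, preprint, arXiv:1903.00632.

\bibitem[BH]{bh} E. B\'edos and P. de la Harpe, Moyennabilit\'e int\'erieure des groupes: d\'efinitions et exemples, \textit{Enseign. Math. (2)} \textbf{32} (1986), 139--157.

\bibitem[Ef]{ef} E. G. Effros, Property $\Gamma$ and inner amenability, \textit{Proc. Amer. Math. Soc.} \textbf{47} (1975), 483--486.

\bibitem[EJZ]{ejz} M. Ershov and A. Jaikin-Zapirain, Property (T) for noncommutative universal lattices, \textit{Invent. Math.} \textbf{179} (2010), 303--347.

\bibitem[F]{fo} S. R. Foguel, On the ``zero-two'' law, \textit{Israel J. Math.} \textbf{10} (1971), 275--280.

\bibitem[JS]{js} V. F. R. Jones and K. Schmidt, Asymptotically invariant sequences and approximate finiteness, \textit{Amer. J. Math.} \textbf{109} (1987), 91--114.

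\bibitem[Ka]{ka} M. Kassabov, Universal lattices and unbounded rank expanders, \textit{Invent. Math.} \textbf{170} (2007), 297--326.

\bibitem[Ke]{ke} A. S. Kechris, \textit{Global aspects of ergodic group actions}, Math. Surveys Monogr., 160, Amer. Math. Soc., Providence, RI, 2010.

\bibitem[Ki1]{ki1} Y. Kida, Inner amenable groups having no stable action, \textit{Geom. Dedicata} \textbf{173} (2014), 185--192.

\bibitem[Ki2]{ki2} Y. Kida, Stable actions of central extensions and relative property (T), \textit{Israel J. Math.} \textbf{207} (2015), 925--959.

\bibitem[KTD1]{ktd1} Y. Kida and R. Tucker-Drob, Inner amenable groupoids and central sequences, \textit{Forum Math. Sigma} \textbf{8} (2020), arXiv:1810.11569.

\bibitem[KTD2]{ktd2} Y. Kida and R. Tucker-Drob, Groups with infinite FC-center have the Schmidt property, arXiv:1901.08735.

\bibitem[L]{li} H. Li, A finitely generated inner amenable group whose von Neumann algebra does not have property Gamma, preprint, arXiv:2612.12414.

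\bibitem[PV]{pv} S. Popa and S. Vaes, On the fundamental group of $\mathrm{II}_1$ factors and equivalence relations arising from group actions, in \textit{Quanta of maths}, 519--541, Clay Math. Proc., 11, Amer. Math. Soc., Providence, RI, 2010.

\bibitem[R]{ro} D. J. S. Robinson, \textit{A course in the theory of groups}, second edition, Grad. Texts in Math., 80, Springer-Verlag, New York, 1996.

\bibitem[Sc]{sc} K. Schmidt, Some solved and unsolved problems concerning orbit equivalence of countable group actions, in \textit{Proceedings of the conference on ergodic theory and related topics, II (Georgenthal, 1986)}, 171--184, Teubner-Texte Math., 94, Teubner, Leipzig, 1987.

\bibitem[TD]{td} R. Tucker-Drob, Invariant means and the structure of inner amenable groups, \textit{Duke Math. J.} \textbf{169} (2020), 2571--2628, arXiv:1407.7474.

\bibitem[V]{va} S. Vaes, An inner amenable group whose von Neumann algebra does not have property Gamma, \textit{Acta Math.} \textbf{208} (2012), 389--394.

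\end{thebibliography}

\end{document}
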